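# Quasiconvexity and existence of minimizers in finitely-strained solids with energy blowing up under compression

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hyperelastic solids are considered in any dimension $d\ge2$, with a stored energy that tends to infinity as $\det F\to0+$. The energy is assumed comparable to $|F|^p+|F^{-1}|^p\det F$ with $p>d$, or to a more general function that is stable under products and inversion. It need not be polyconvex. The energy functional is proved to be weakly lower semicontinuous on $W^{1,p}$ if and only if the stored energy is $W^{1,p}$-quasiconvex, and minimizers then exist. This answers Problem 1 of Ball's list for this class of energies. Without quasiconvexity, the relaxation is given by the quasiconvex envelope. The tool is a cut-off theorem which changes the boundary values of a deformation by transport and composition, and so keeps the determinant positive.

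## 1 Introduction – solids resisting total compression

Equilibria of a hyperelastic body $\Omega\subset\mathbb R^d$ are sought by minimizing an energy whose main part is $\int_\Omega W(\nabla y)\,dx$. A realistic stored energy satisfies

$$W(F)\to\infty\ \text{ as }\det F\to0+,\qquad W(F)=\infty\ \text{ if }\det F\le0. \tag{1.1}$$

For continuous integrands with $0\le W\le C(1+|F|^p)$, weak lower semicontinuity is equivalent to quasiconvexity [1, 18]. This bound contradicts (1.1), and existence under (1.1) has rested on polyconvexity [3]. Proving existence for quasiconvex energies satisfying (1.1) is Problem 1 in [5].

The obstacle is the cut-off in Morrey's argument. A deformation $y$ close to $x\mapsto Ax$ is given affine boundary values by forming $\chi y+(1-\chi)Ax$, and the determinant of this map may be negative.

Ball and Murat [6] showed that $W^{1,p}$-quasiconvexity is necessary for lower semicontinuity. Jensen's inequality for all homogeneous gradient Young measures is sufficient, but is a priori stronger, cf. [17]. The determinant constraint was treated in [16] for $p<d$, where deformations can be discontinuous. In the plane, there are results for uniformly bi-Lipschitz maps [8], for uniformly quasiconformal maps [7], and under a strengthened notion of quasiconvexity [2]. Conti and Dolzmann [10] proved an upper bound for the relaxation, and identified the relaxation when the quasiconvex envelope is polyconvex. We know of no earlier result for $d\ge3$ and $p>d$ in which quasiconvexity alone yields lower semicontinuity under (1.1).

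Our construction has a parallel in the Eulerian treatment of finite strains in [19]. There the deformation gradient changes only by transport along a regular velocity field. It is thus multiplied by invertible matrices, which preserves local invertibility without any convexity of the energy. Our static cut-off is also multiplicative. Deformations are composed with regular flows and with their own return mappings, and the energy is controlled in both the reference and the actual configuration.

The result has the following features:

- ⊕ The condition for lower semicontinuity is both necessary and sufficient, in every dimension.
- ⊕ Frame-indifferent, anisotropic and multi-well energies satisfying (1.1) are allowed.
- ⊕ Neither a pointwise bound on strain nor a strain gradient is used.
- ⊕ The relaxation is identified without assuming the envelope polyconvex.

It also has limits:

- ⊖ A two-sided growth condition, stable under inversion and with $p>d$, is required. The bare growth $|F|^p+(\det F)^{-s}$ and incompressible materials are not covered.
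- ⊖ Quasiconvexity is tested in $W^{1,p}_0$, as necessity dictates. We do not prove that Lipschitz test maps suffice.

| Symbol | Meaning |
|---|---|
| $y,\ F=\nabla y,\ \xi$ | deformation, its gradient, return mapping |
| ${\rm GL}^+$ | $d\times d$ matrices with positive determinant |
| $W,\ W^{\rm qc}$ | stored energy and its quasiconvex envelope |
| $\Phi,\ \Phi_K$ | growth gauge and its truncation |
| $E(u;D),\ E_K(u;D)$ | $\int_D\Phi(\nabla u)\,dx$ and $\int_D\Phi_K(\nabla u)\,dx$ |
| $\Sigma(s,t)$ | the shell $\{e^s<\lvert x\rvert<e^t\}$ |
| $u_\tau$ | the translate $u(\cdot-\tau)+\tau$ |

*Table 1. Basic notation.*

Several devices are borrowed. Pulling a map back by an immersion of a punctured space is Kirby's torus trick [15]. The threefold product in Step 4 is a form of the wrapping construction of Edwards and Kirby [11]. Refining a map towards the boundary with bounded distortion is Sullivan's idea for Lipschitz homeomorphisms [20]. Averaging a composition over translations comes from [10]. What is added here is a way to run these constructions when the energy density is merely integrable. The punctures are made exponentially small, and the remaining errors are absorbed by the cut-off estimate itself.

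Section 2 specifies the energies. Section 3 states and proves the results.

## 2 The model and its energetics

### 2.1 Finite-strain kinematics and transport

Let $d\ge2$ and $p>d$. Sobolev maps are identified with their continuous representatives. If the actual configuration moves with a Lipschitz velocity $v$, then the deformation gradient and the return mapping $\xi=y^{-1}$ obey

$$\dot F=(\nabla v)F,\qquad \dot\xi=0, \tag{2.1}$$

where the dot denotes the convective derivative. After unit time, $F$ has been multiplied by a matrix $P\in{\rm GL}^+$. Also $\nabla\xi=F^{-1}\circ\xi$, so an energy $\Phi(\nabla\xi)$ per actual volume equals $\Phi(F^{-1})\det F$ per referential volume. The growth conditions below respect both operations.

### 2.2 Stored energies

A *gauge* is a continuous function $\Phi:\mathbb R^{d\times d}\to[1,\infty]$, finite exactly on ${\rm GL}^+$, such that

$$\Phi(F)\ge|F|^p, \tag{2.2a}$$
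$$\Phi(FG)\le C\,\Phi(F)\Phi(G), \tag{2.2b}$$
$$\Phi(F^{-1})\det F\le C\,\Phi(F)\quad\text{on }{\rm GL}^+, \tag{2.2c}$$
$$\Phi(F)=\phi(\mathbf M(F))\ \text{ with }\phi\ge0\text{ convex and lower semicontinuous}. \tag{2.2d}$$

Here $\mathbf M(F)$ lists all minors of $F$. The stored energy $W:\mathbb R^{d\times d}\to[0,\infty]$ is assumed continuous on ${\rm GL}^+$, with

$$c_W\Phi-C_W\le W\le C_W\Phi\qquad\text{for some }c_W,C_W>0. \tag{2.3}$$

Only the gauge is polyconvex. Since $|F^{-1}|^p\det F\ge(\det F)^{1-p/d}$, conditions (2.2a,c) and (2.3) imply (1.1).

By (2.2b), multiplication on either side by matrices from a compact subset of ${\rm GL}^+$ changes $\Phi$ by a bounded factor. For the matrix $P$ generated by (2.1), split the time interval into at most $1+\int_0^1|\nabla v|\,dt$ pieces, on each of which this integral is at most one. This gives $m>0$ such that

$$\Phi(P^{\pm1})\le C\exp\Big(m\int_0^1|\nabla v|\,dt\Big). \tag{2.4}$$

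**Example 2.1 (Gauges).** For $s>0$, the function

$$\Phi(F)=1+|F|^p+\frac{|{\rm Cof}F|^p}{(\det F)^{p-1}}+(\det F)^{-s}+(\det F)^{1+s}$$

is a gauge. Each term is submultiplicative and convex in the minors. The operation in (2.2c) exchanges the second term with the third, and the fourth with the fifth. For $s\le p/d-1$, this gauge is comparable to $|F|^p+|F^{-1}|^p\det F$. If $d=3$, one may add $|{\rm Cof}F|^q+|F|^q(\det F)^{1-q}$ for any $q\ge1$.

**Example 2.2 (Several phases).** With such a $\Phi$ and matrices $U_1,\dots,U_n\in{\rm GL}^+$, the frame-indifferent energy $W(F)=\min_i\Phi(FU_i^{-1})$ satisfies (2.3).

## 3 The analysis – lower semicontinuity and minimizers

### 3.1 Definition of quasiconvexity and the main results

**Definition 3.1.** With $B_1$ the unit ball, put

$$W^{\rm qc}(A)=\inf_{\varphi\in W_0^{1,p}(B_1;\mathbb R^d)}\frac1{|B_1|}\int_{B_1}W(A+\nabla\varphi)\,dx.$$

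We call $W$ *quasiconvex* if $W=W^{\rm qc}$. This is the $W^{1,p}$-quasiconvexity of [6].

By scaling, any ball may replace $B_1$. Jensen's inequality and (2.2d) show that $W^{\rm qc}$ satisfies (2.3). On ${\rm GL}^+$, it is the infimum of the functions $A\mapsto|B_1|^{-1}\int_{B_1}W(A\nabla z)\,dx$ over $z\in{\rm id}+W^{1,p}_0$ with $E(z;B_1)<\infty$. These functions are continuous by dominated convergence, so $W^{\rm qc}$ is Borel.

Let $\Omega$ be a bounded Lipschitz domain, and let $\Gamma_{\rm D}\subset\partial\Omega$ have positive surface measure. For $g\in L^1(\Omega;\mathbb R^d)$ and $k\in L^1(\partial\Omega;\mathbb R^d)$, set

$$I(y)=\int_\Omega W(\nabla y)\,dx,\qquad \mathcal J(y)=I(y)-\int_\Omega g\cdot y\,dx-\int_{\partial\Omega}k\cdot y\,dS.$$

Define $I^{\rm qc}$ and $\mathcal J^{\rm qc}$ in the same way with $W^{\rm qc}$. Given $y_{\rm D}\in W^{1,p}(\Omega;\mathbb R^d)$ with $I(y_{\rm D})<\infty$, let $\mathcal Y$ be the set of $y\in W^{1,p}(\Omega;\mathbb R^d)$ equal to $y_{\rm D}$ on $\Gamma_{\rm D}$.

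**Theorem 3.2 (Relaxation, lower semicontinuity, existence).** *Let (2.2) and (2.3) hold. Then:*

*(i) If $y_n\rightharpoonup y$ in $W^{1,p}$, then $\liminf I(y_n)\ge I^{\rm qc}(y)$. Every $y\in W^{1,p}$ is the weak limit of maps $y_n$, equal to $y$ near $\partial\Omega$, with $I(y_n)\to I^{\rm qc}(y)$.*

*(ii) The functional $I$ is sequentially weakly lower semicontinuous on $W^{1,p}$ if and only if $W$ is quasiconvex.*

*(iii) The minimum of $\mathcal J^{\rm qc}$ on $\mathcal Y$ is attained and equals $\inf_{\mathcal Y}\mathcal J$. If $W$ is quasiconvex, then $\mathcal J$ has a minimizer on $\mathcal Y$. It then also has one under the non-interpenetration constraint $\int_\Omega\det\nabla y\,dx\le|y(\Omega)|$, provided $y_{\rm D}$ satisfies this constraint.*

The theorem rests on the following result. Its constants depend only on $d$, $p$ and $\Phi$.

**Theorem 3.3 (Cut-off with positive determinant).** *There are $C_*,C\ge1$ and $\varepsilon_0\in(0,1]$ with the following property. Let $U$ be an open ball or the exterior of a closed ball. Let $h>0$ and $N=\{x:{\rm dist}(x,\partial U)<C_*h\}$. Suppose that $w\in W^{1,p}(N;\mathbb R^d)$ satisfies, for some $\delta\in(0,\varepsilon_0]$,*

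$$C_*\sup_N|w-{\rm id}|\le\delta h,\qquad C_*E(w;N)\le h^d\exp(\delta^{-1/2}). \tag{3.1}$$

*Then there is $z\in W^{1,p}(N;\mathbb R^d)$ with $E(z;N)\le C\,E(w;N)$ and*

$$z={\rm id}\text{ on }N\setminus U,\qquad z=w\text{ on }\{x\in N\cap U:{\rm dist}(x,\partial U)>C_*h/2\},\qquad |z-{\rm id}|\le C_*h. \tag{3.2}$$

### 3.2 Some auxiliary results

For $K\ge1$, define

$$\Phi_K(F)=|F|^p+\min(\Phi(F),K).$$

This function is finite and continuous on $\mathbb R^{d\times d}$ and has $p$-growth. Hence $E_K$ is strongly continuous on $W^{1,p}$ over bounded sets. Moreover $1\le\Phi_K\le2\Phi$, and $\Phi_K$ satisfies (2.2b) with a constant independent of $K$.

**Lemma 3.4.** *If $D$ is bounded and open and $z_K\rightharpoonup z$ in $W^{1,p}(D;\mathbb R^d)$ as $K\to\infty$, then $E(z;D)\le\liminf E_K(z_K;D)$.*

*Proof.* We may assume $E_K(z_K;D)$ bounded. The minors of $\nabla z_K$ converge weakly in $L^{p/d}$ to those of $\nabla z$ [3]. The sets $\{\Phi(\nabla z_K)>K\}$ have measure $O(1/K)$. Replacing $\mathbf M(\nabla z_K)$ by $\mathbf M(\mathbb I)$ on these sets therefore does not change the weak $L^1$-limit. The claim follows from the convexity of $\phi$. ∎

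**Lemma 3.5 (Return mapping, cf. [4, 21]).** *Let $D$ be bounded and open, and let $u\in W^{1,p}(D;\mathbb R^d)$ satisfy $E(u;D)<\infty$ and $|u-{\rm id}|\le\varepsilon$. On $V=\{x\in D:{\rm dist}(x,\partial D)>2\varepsilon\}$ there is $\xi\in W^{1,p}(V;\mathbb R^d)$ such that $u\circ\xi={\rm id}$ on $V$, $\xi\circ u={\rm id}$ on $u^{-1}(V)$, and $E(\xi;V)\le CE(u;D)$.*

*Proof.* The degree of $u$ on $\{x\in D:{\rm dist}(x,\partial D)>\varepsilon/2\}$ is one at every point of $V$, and this set contains $u^{-1}(V)$. Since $\det\nabla u>0$ a.e., the degree and area formulas for $p>d$ [13] show that a.e. $x'\in V$ has exactly one preimage $\xi(x')$. For $\psi\in C_c^\infty(V)$, Piola's identity gives

$$\int_V\xi_i\,\partial_j\psi=\int_Dx_i\,(\partial_j\psi)(u)\det\nabla u=-\int_D({\rm Cof}\nabla u)_{ji}\,\psi(u)=-\int_V\big[(\nabla u)^{-1}\circ\xi\big]_{ij}\,\psi.$$

Thus $\nabla\xi=(\nabla u)^{-1}\circ\xi$, and (2.2c) gives the energy bound. In particular, $\xi$ has a continuous representative. Both inversion identities hold a.e., and hence everywhere. ∎

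**Lemma 3.6 (Averaging, cf. [10]).** *Let $\Psi$ be $\Phi$ or $\Phi_K$. Let $a\in W^{1,p}(V;\mathbb R^d)$ and $b\in W^{1,p}(D;\mathbb R^d)$, with $D$ bounded and the $\rho$-neighbourhood of $b(D)$ relatively compact in $V$. Then $a_\tau\circ b\in W^{1,p}(D;\mathbb R^d)$ for a.e. $|\tau|<\rho$, and*

$$\int_{|\tau|<\rho}\int_D\Psi\big(\nabla(a_\tau\circ b)\big)\,dx\,d\tau\le C\int_V\Psi(\nabla a)\,dx\int_D\Psi(\nabla b)\,dx.$$

*The same holds for $a\circ b_\tau$ on $D+\tau$.*

*Proof.* Let smooth maps $a_n$ converge to $a$ in $W^{1,p}$ on that neighbourhood. By Fubini's theorem,

$$\int_{|\tau|<\rho}\int_D|\nabla a_n-\nabla a|^p(b(x)-\tau)\,|\nabla b(x)|^p\,dx\,d\tau\to0.$$

Hence $\nabla(a_\tau\circ b)=\nabla a(b-\tau)\nabla b$ for a.e. $\tau$. Submultiplicativity and Fubini's theorem give the bound. Finally, $a\circ b_\tau=(a_{-\tau}\circ b)_\tau$. ∎

We next use the relative local h-principle for immersions, see [12, Theorem 3.1.1 and Section 7.2]. A *formal immersion* is a pair $(f,G)$ of smooth maps with values in $\mathbb R^d\times{\rm GL}^+$. It is *holonomic* where $G=\nabla f$.

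> **(H)** Let $P\subset\mathbb R^d$ be a compact polyhedron of dimension at most $d-1$, and let $P_0\subset P$ be a subpolyhedron. Let $(f,G)$ be a formal immersion near $P$ that is holonomic near $P_0$. Then, on a smaller neighbourhood of $P$, there is a smooth homotopy of formal immersions from $(f,G)$ to a holonomic one, which is stationary near $P_0$.

For an open set $U\ne\mathbb R^d$, let $\mathcal Q$ consist of the maximal closed dyadic cubes $Q$ with side $\ell_Q\le1$ and $3Q\subset U$. They tile $U$. The sides of touching cubes differ by a factor of at most two, and the enlarged cubes $Q^*=\frac98Q$ meet only if the cubes touch. Let $x_Q$ be the centre of $Q$, and let $n_Q\in\mathbb Z^d$ be the lowest corner of the unit lattice cube containing $Q$.

Call $Q$ *inner* if it and all cubes touching it have side one. Otherwise call it a *layer cube*. Layer cubes satisfy $\ell_Q\le{\rm dist}(Q,\partial U)\le C\ell_Q$. Fix $\kappa=e^{-30}$.

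**Lemma 3.7 (Punctured immersion).** *There is a finite set $\mathcal F$ of smooth maps $[-\frac9{16},\frac9{16}]^d\to\mathbb R^d$, depending only on $d$, such that every such $U$ admits a smooth map $\pi:U\to\mathbb R^d$ with these properties:*

*(a) $\pi={\rm id}$ near the union of the inner cubes;*

*(b) $\pi(x_Q+\ell_Q\,\cdot)-n_Q\in\mathcal F$ for every $Q\in\mathcal Q$;*

*(c) $\det\nabla\pi>0$ outside the open balls $B(x_Q,\kappa\ell_Q)$ of the layer cubes.*

*Proof.* Let $(\chi_Q)$ be the partition of unity obtained by normalizing rescaled copies of one bump function, with $\chi_Q$ supported in the interior of $Q^*$. Put

$$f=\sum_Q\chi_Qf_Q,\qquad G=\sum_Q\chi_Q\,\ell_Q^{-1}\,\mathbb I,$$

where $f_Q(x)=x$ if $\ell_Q=1$, and $f_Q(x)=n_Q$ otherwise. This formal immersion equals $({\rm id},\mathbb I)$ near the inner cubes. Its *type* at $Q$ is the rescaled pair

$$\big(f(x_Q+\ell_Q\,\cdot)-n_Q,\ \ell_QG(x_Q+\ell_Q\,\cdot)\big)\quad\text{on }[-\tfrac9{16},\tfrac9{16}]^d.$$

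Only finitely many types occur as $Q$ and $U$ vary. Indeed, the relative sizes and positions of touching cubes, and the differences $n_{Q'}-n_Q$, take finitely many values.

Colour the layer cubes with a number of colours depending only on $d$, so that touching cubes have different colours. We treat one colour at a time. Let $Z$ be the union of the inner cubes and the boundaries of the cubes already treated. Assume inductively that $(f,G)$ is holonomic near $Z$ and has finitely many types.

For a cube $Q$ of the next colour, apply (H) in rescaled coordinates with $P=\partial Q$ and $P_0=\partial Q\cap Z$. Evaluate the homotopy at the time $\beta(x)$, where $\beta:\mathbb R^d\to[0,1]$ is smooth and equals one near $\partial Q$. Take the support of $\beta$ inside $Q^*$, and so close to $\partial Q$ that it meets $Z$ only where the homotopy is stationary. The new pair is holonomic near $\partial Q$ and unchanged near $Z$.

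Make this choice once for each combination of a type and a rescaled set $Z\cap Q^*$. There are finitely many such combinations. Cubes of one colour have disjoint enlargements, so the modifications do not interfere, and again only finitely many types occur.

After the last colour, $\det\nabla f>0$ on the collar $\{x\in Q:{\rm dist}(x,\partial Q)\le\eta\ell_Q\}$ of each layer cube, with a uniform $\eta>0$. Flow the centred unit cube along a radial field $\zeta(x)x$, where $\zeta\ge0$ is compactly supported in its interior and positive off the collar. After a long enough time, this gives a diffeomorphism that is the identity near the boundary and maps the complement of $B(0,\kappa)$ into the collar. Precomposing $f$ with its rescaled copy in every layer cube gives $\pi$. ∎

### 3.3 Proof of Theorem 3.3

There are six steps. Steps 1–5 prove the theorem with $E_K(z;N)$ in place of $E(z;N)$, uniformly in $K$. The constants $c,C$ never depend on $K$ or $\varepsilon_0$. The number $\varepsilon_0$ is decreased finitely many times, independently of $K$.

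*Step 1: the filling problem.* Let $\Sigma=\Sigma(-1,22)$ and $B=\{|x|<e^{22}\}$. Call $u\in W^{1,p}(\Sigma;\mathbb R^d)$ *admissible* if, for some $\varepsilon\in(0,\varepsilon_0]$,

$$|u-{\rm id}|\le\varepsilon,\qquad M:=E(u;\Sigma)\le\exp(\varepsilon^{-1/2}). \tag{3.3}$$

Note that $M\ge|\Sigma|\ge1$. A *filling* of $u$ is a map $z\in W^{1,p}(B;\mathbb R^d)$ with $z=u$ near $\partial B$ and $|z|\le2e^{22}$. Define

$$\Lambda_K=\sup_{u\text{ admissible}}\ \inf_{z\text{ filling of }u}\frac{E_K(z;B)}{E(u;\Sigma)}.$$

An additive cut-off ${\rm id}+\chi(u-{\rm id})$ is a filling with $E_K\le C(M+K)$. Hence $\Lambda_K<\infty$. We shall bound $\Lambda_K$ independently of $K$.

*Step 2: from fillings to cut-offs.* We claim that, for a large enough $C_*$, every $w$ satisfying (3.1) admits a map $z$ satisfying (3.2) and

$$E_K(z;N)\le C(1+\Lambda_K)E(w;N). \tag{3.4}$$

By scaling, let $h=1$. Take $\pi$ from Lemma 3.7. By (b), $\pi(Q^*)\subset B(n_Q,C)$ for each layer cube $Q$. These balls lie in $N$ if $C_*$ is large.

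Let $Q$ be a layer cube, and put $Q^\circ=Q\setminus B(x_Q,2\kappa\ell_Q)$. Properties (b) and (c) give the following uniform facts for $x\in Q^\circ$:

- On $B(x,c\ell_Q)$, the matrices $\ell_Q\nabla\pi$ lie in a fixed compact subset of ${\rm GL}^+$.
- On this ball, $\pi$ is a diffeomorphism whose inverse is $C\ell_Q$-Lipschitz.
- Its image contains a ball of fixed radius around $\pi(x)$.

Since $|w-{\rm id}|\le1/C_*$ is small, there is a unique $\widetilde w(x)\in B(x,c\ell_Q)$ with

$$\pi(\widetilde w(x))=w(\pi(x)).$$

It satisfies $|\widetilde w(x)-x|\le C\ell_Q\sup|w-{\rm id}|$. By uniqueness, the definitions in touching cubes agree. By (a) and (b), $\pi$ is the identity on a neighbourhood of the inner cubes of uniform width, so $\widetilde w=w$ near the inner cubes.

Locally $\widetilde w=\pi^{-1}\circ w\circ\pi$, so $\Phi(\nabla\widetilde w)\le C\,\Phi(\nabla w)\circ\pi$. On $Q^\circ$, the map $\pi$ has bounded multiplicity and Jacobian at least $c\ell_Q^{-d}$. Therefore

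$$E(\widetilde w;Q^\circ)\le C\ell_Q^d\,E\big(w;B(n_Q,C)\big). \tag{3.5}$$

With $s=e^{-22}\ell_Q/4$, the map $u(x)=(\widetilde w(x_Q+sx)-x_Q)/s$ is defined on $\Sigma$. It satisfies

$$|u-{\rm id}|\le C\sup|w-{\rm id}|,\qquad E(u;\Sigma)\le CE\big(w;B(n_Q,C)\big).$$

By (3.1), it is admissible with $\varepsilon=\delta$ if $C_*$ is large. Take a filling with energy at most $(1+\Lambda_K)E(u;\Sigma)$, and scale it back to $B(x_Q,\ell_Q/4)$.

Define $z$ by these fillings in the balls, by $\widetilde w$ in the rest of the layer cubes, by $w$ in the inner cubes, and by the identity outside $U$. In a layer cube,

$$|z-{\rm id}|\le C\ell_Q\le C\,{\rm dist}(\cdot,\partial U),$$

so $z$ is continuous across $\partial U$. The cubes with a given $n_Q$ have total volume at most one, and the balls $B(n,C)$, $n\in\mathbb Z^d$, have bounded overlap. Summing (3.5) and the energies of the fillings gives $z\in W^{1,p}(N;\mathbb R^d)$ and (3.4). For large $C_*$, (3.2) holds too. We now fix $C_*$.

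*Step 3: shrinking the puncture.* From here through Step 5, let $u$ satisfy (3.3). For an increasing, piecewise $C^1$ bijection $f$ of $\mathbb R$, define

$$R_f(x)=e^{f(\log|x|)}\frac{x}{|x|},\qquad u^f=R_f^{-1}\circ u\circ R_f.$$

When $f(t)=t+s$, this is the scaled map $u^{[s]}(x)=e^{-s}u(e^sx)$.

Put $\alpha=d/(2m+1)$, with $m$ from (2.4), and $T=1/(4\varepsilon)$. Choose $f$ continuous, with

$$f(t)=t\ \text{ for }t\ge21,\qquad f(t)=t+T\ \text{ for }t\le20-T,$$

and $f'(t)=\varepsilon+\beta e^{\alpha(t-21)}$ in between. Continuity determines $\beta$, and $\alpha/2\le\beta\le\alpha$ for small $\varepsilon$. Thus

$$\varepsilon\le f'\le C,\qquad f'(t)\ge ce^{\alpha t}\quad\text{for }t\le23. \tag{3.6}$$

The map $u^f$ is defined on $\Sigma(-1-T,22)$. It equals $u$ near $\partial B$ and equals $u^{[T]}$ on $\Sigma(-1-T,19-T)$.

Write $t=\log|x|$ and $t'=\log|u^f(x)|$. By (3.3), $|f(t')-f(t)|\le C\varepsilon$. Hence $|t'-t|\le C$ by (3.6). We have

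$$\nabla R_f(x)=e^{f(t)-t}J(x),\qquad J(x)=\mathbb I+(f'(t)-1)\frac{x\otimes x}{|x|^2}.$$

The matrix $J$ is generated in (2.1) by the constant velocity gradient $(\log f'(t))\,x\otimes x/|x|^2$. So (2.4) gives $\Phi(J^{\pm1})\le Cf'(t)^{-m}$.

The chain rule applies to $u^f$ because $\det\nabla u>0$ a.e., so the two spheres where $R_f^{-1}$ is not $C^1$ have null preimages. It gives

$$\Phi(\nabla u^f(x))\le Ce^{-2m\alpha t}\,\Phi\big(\nabla u(R_f(x))\big).$$

Also $\det\nabla R_f(x)\ge ce^{-dt}f'(t)\ge ce^{(\alpha-d)t}$. Since $(2m+1)\alpha=d$, changing variables yields

$$E\big(u^f;\Sigma(-1-T,22)\big)\le CM. \tag{3.7}$$

*Step 4: joining $u$ to its scaled copy.* Let $\bar u=u^{[9]}$. We construct a map $z_0\in W^{1,p}(\Sigma(0,9);\mathbb R^d)$, bounded by $C$, which equals $u$ near the outer sphere and $\bar u$ near the inner sphere, with

$$E_K\big(z_0;\Sigma(0,9)\big)\le C(1+\Lambda_K)\exp(C\varepsilon^{-1/2}). \tag{3.8}$$

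A transition in the opposite direction is immediate. Let $f_1(t)=t$ for $t\le4$, let $f_1(t)=t+9$ for $t\ge5$, and let $f_1$ be affine in between. Put $b=u^{f_1}$. On $\Sigma(-1,13)$, the maps $u,\bar u,b$ are within $C\varepsilon$ of the identity and have energy at most $CM$. Moreover,

$$b=u\ \text{ on }\Sigma(-1,3.5),\qquad b=\bar u\ \text{ on }\Sigma(5.5,13).$$

Let $\xi$ be the return mapping of $b$ given by Lemma 3.5. It is defined on $\Sigma(-0.9,12)$, is within $C\varepsilon$ of the identity, and has energy at most $CM$.

The composition $u\circ\xi\circ\bar u$ has the boundary values we want, but its energy may be infinite. We therefore translate its factors. Put

$$\theta=1-d/p,\qquad \rho=(\varepsilon^3/M)^{1/\theta^2}.$$

For $|\sigma|,|\tau|<\rho$, define on $\Sigma(-0.8,11)$

$$v_\sigma=\xi\circ\bar u_\sigma,\qquad w_\tau=u_\tau\circ\xi.$$

By Lemma 3.6 and Chebyshev's inequality, there are measurable sets $\mathcal S,\mathcal T\subset B(0,\rho)$, each of at least half the measure of this ball, with the following property. For $\sigma\in\mathcal S$ and $\tau\in\mathcal T$, the maps $v_\sigma$ and $w_\tau$ belong to $W^{1,p}$ and have energy at most $C\rho^{-d}M^2$.

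We have $\xi\circ\bar u={\rm id}$ on $\Sigma(6,8)$ and $u\circ\xi={\rm id}$ on $\Sigma(1,3)$. By Morrey's inequality, $u,\bar u,\xi$ are locally $\theta$-Hölder with constant $CM^{1/p}$. Hence

$$\sup_{\Sigma(6,8)}|v_\sigma-{\rm id}|+\sup_{\Sigma(1,3)}|w_\tau-{\rm id}|\le CM\rho^{\theta^2}=C\varepsilon^3.$$

Fix $h=1/(10C_*)$. Since $\rho^{-d}M^2\le C\exp(C\varepsilon^{-1/2})$, condition (3.1) holds with $\delta=\varepsilon^2$ for small $\varepsilon_0$ in both of these cases:

- $w=v_\sigma$ and $U=\{|x|<e^7\}$;
- $w=w_\tau$ and $U=\{|x|>e^2\}$.

Step 2 now gives maps $\widehat v_\sigma$ and $\widehat w_\tau$ on $\Sigma(-0.8,11)$, within $1/10$ of the identity, such that

$$\widehat v_\sigma=\begin{cases}v_\sigma&\text{if }\log|x|\le6,\\ {\rm id}&\text{if }\log|x|\ge8,\end{cases}\qquad \widehat w_\tau=\begin{cases}{\rm id}&\text{if }\log|x|\le1,\\ w_\tau&\text{if }\log|x|\ge3,\end{cases}$$

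and

$$E_K(\widehat v_\sigma)+E_K(\widehat w_\tau)\le C(1+\Lambda_K)\rho^{-d}M^2. \tag{3.9}$$

These maps can be chosen measurably in the parameter. Fix a smooth cut-off $\chi$ equal to one for $\log|x|\le6.1$ and zero for $\log|x|\ge7.9$. Then

$$\widehat v_\sigma-{\rm id}-\chi(v_\sigma-{\rm id})\in W_0^{1,p}(\Sigma(6,8);\mathbb R^d).$$

Both $E_K$ and the supremum norm are continuous on $W^{1,p}$. After doubling our bounds, we may therefore replace this difference by the first suitable term of a fixed dense sequence in that space. As $\sigma\mapsto v_\sigma\in W^{1,p}$ is measurable, so is this choice. The same argument applies to $\widehat w_\tau$.

Now define

$$\widetilde z=\begin{cases}u_\tau\circ\widehat v_\sigma&\text{on }\Sigma(4,10),\\ \widehat w_\tau\circ\bar u_\sigma&\text{on }\Sigma(-0.5,5).\end{cases}$$

On the overlap, both expressions equal $u_\tau\circ\xi\circ\bar u_\sigma$. Apply Lemma 3.6 to the first expression in $\tau$ for fixed $\sigma$, and to the second in $\sigma$ for fixed $\tau$. By (3.9) and Fubini's theorem, there is a pair $(\sigma,\tau)\in\mathcal S\times\mathcal T$ for which $\widetilde z\in W^{1,p}$ and

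$$E_K\big(\widetilde z;\Sigma(-0.5,10)\big)\le C(1+\Lambda_K)\rho^{-2d}M^3\le C(1+\Lambda_K)\exp(C\varepsilon^{-1/2}).$$

This map equals $u_\tau$ on $\Sigma(8,10)$ and $\bar u_\sigma$ on $\Sigma(-0.5,0.5)$.

To remove the translations, put $H(x)=x+\chi_1(x)\tau+(1-\chi_1(x))\sigma$. Here $\chi_1$ is a fixed smooth cut-off equal to zero for $\log|x|\le4$ and one for $\log|x|\ge5$. The map $H$ is a diffeomorphism with $|\nabla H-\mathbb I|\le C\rho$. Then $z_0=H^{-1}\circ\widetilde z\circ H$ has the required boundary values and satisfies (3.8).

*Step 5: self-similar filling and absorption.* Set $z_1=z_0^{[9n]}$ on $\Sigma(-9n,9-9n)$ for $n=0,1,\dots$, and $z_1(0)=0$. Consecutive pieces agree near their common sphere, by the boundary values of $z_0$. Their energies are $e^{-9dn}E_K(z_0)$, and $|z_1(x)|\le C|x|$. Thus $z_1\in W^{1,p}(\{|x|<e^9\};\mathbb R^d)$, it equals $u$ near the boundary, and $E_K(z_1)\le2E_K(z_0)$.

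Define

$$z=u^f\ \text{ for }\log|x|\ge9-T,\qquad z=z_1^{[T]}\ \text{ for }\log|x|<9-T.$$

This is a filling of $u$. By (3.7), (3.8) and $T=1/(4\varepsilon)$,

$$E_K(z;B)\le CM+C(1+\Lambda_K)\exp\Big(C\varepsilon^{-1/2}-\frac d{4\varepsilon}\Big).$$

For small $\varepsilon_0$, the last term is at most $\frac12(1+\Lambda_K)$. Divide by $M\ge1$ and take the supremum over admissible $u$. This gives $\Lambda_K\le C+\frac12\Lambda_K$. Since $\Lambda_K$ is finite by Step 1,

$$\Lambda_K\le2C\qquad\text{for all }K\ge1. \tag{3.10}$$

*Step 6: limit passage for $K\to\infty$.* Let $w$ satisfy (3.1). By (3.4) and (3.10), there are maps $z_K$ satisfying (3.2) with $E_K(z_K;N)\le CE(w;N)$. They are bounded in $W^{1,p}$, so a subsequence converges weakly and locally uniformly to some $z$. The conditions (3.2) pass to the limit, and Lemma 3.4 gives $E(z;N)\le CE(w;N)$. ∎

### 3.4 Proof of Theorem 3.2

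Constants may now depend on $W$. Those written $C_A$ also depend on a matrix $A\in{\rm GL}^+$. We write $B_r=B(0,r)$.

*Step 1: the lower bound.* We use the blow-up method of [14]. Let $y_n\rightharpoonup y$. Passing to a subsequence, we may assume that $I(y_n)$ converges to a finite limit and that $W(\nabla y_n)\,dx$ converges weakly* to a measure $\mu$. Then $y_n\to y$ uniformly. By (2.3) and Lemma 3.4, $E(y;\Omega)<\infty$, so $\det\nabla y>0$ a.e.

At a.e. $x_0$, the map $y$ is differentiable with $A=\nabla y(x_0)\in{\rm GL}^+$, and $\mu$ has a finite density $\mu'(x_0)$. It suffices to prove $\mu'(x_0)\ge W^{\rm qc}(A)$ at such points.

Choose $r_j\to0$, and then $n_j$ so large that the maps

$$u_j(x)=A^{-1}\,\frac{y_{n_j}(x_0+r_jx)-y(x_0)}{r_j}$$

converge uniformly to the identity on $B_1$ and satisfy

$$\limsup_j\int_{B_1}W(A\nabla u_j)\,dx\le|B_1|\,\mu'(x_0).$$

By (2.2b) and (2.3), the energies $E(u_j;B_1)$ are bounded. Along a subsequence, $\Phi(\nabla u_j)\,dx$ converges weakly* to a finite measure $\nu$.

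Take $r<1$ with $\nu(\partial B_r)=0$. Let $U=B_r$, and let $h$ be so small that the layer $N=N_h$ is relatively compact in $B_1$. Condition (3.1) holds for $u_j$ once $\delta$ is small and then $j$ is large. Extend the cut-off from Theorem 3.3 inwards by $u_j$. This gives $z_j\in{\rm id}+W_0^{1,p}(B_r;\mathbb R^d)$. Since $0\le W(AF)\le C_A\Phi(F)$,

$$|B_r|\,W^{\rm qc}(A)\le\int_{B_r}W(A\nabla z_j)\,dx\le\int_{B_1}W(A\nabla u_j)\,dx+C_AE(u_j;N_h).$$

Letting $j\to\infty$, we get

$$|B_r|\,W^{\rm qc}(A)\le|B_1|\,\mu'(x_0)+C_A\,\nu(\overline{N_h}).$$

Now let $h\to0$ and then $r\to1$. This proves the first part of (i).

*Step 2: recovery sequences.* If $I^{\rm qc}(y)=\infty$, take $y_n=y$. Otherwise $E(y;\Omega)<\infty$. Fix $\eta>0$. Let $x_0$ be a point of differentiability of $y$ with $A=\nabla y(x_0)\in{\rm GL}^+$, which is also a Lebesgue point of $\Phi(\nabla y)$ and of $W^{\rm qc}(\nabla y)$. Almost every point is of this kind.

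As $r\to0$, the maps

$$u_r(x)=A^{-1}\,\frac{y(x_0+rx)-y(x_0)}{r}$$

converge uniformly to the identity on $B_1$. Moreover,

$$\Phi(\nabla u_r)\le C_A\Phi(\nabla y(x_0+r\,\cdot)),$$

and the right-hand side converges in $L^1(B_1)$ to a constant.

Let $h$ be small and $s=1-2C_*h$. For small $r$, apply Theorem 3.3 to $u_r$, with $U$ the exterior of $\overline{B_s}$. We obtain a map $z_r$ which equals $u_r$ near $\partial B_1$ and the identity on $B_s$, with

$$E(z_r;B_1\setminus B_s)\le C_Ah.$$

On $B_s$, replace $Az_r$ by $Ax+\varphi(x)$, where $\varphi\in W^{1,p}_0(B_s;\mathbb R^d)$ is almost optimal in Definition 3.1. Fix $h$ small enough and scale back. For every sufficiently small $r$, this gives a map $\widetilde y$ on $B(x_0,r)$ which equals $y$ near the boundary and satisfies

$$|\widetilde y-y|\le\eta,\qquad\int_{B(x_0,r)}W(\nabla\widetilde y)\,dx\le\int_{B(x_0,r)}\big(W^{\rm qc}(\nabla y)+\eta\big)\,dx.$$

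By Vitali's theorem, there are finitely many disjoint closed balls of this kind in $\Omega$ such that the integral of $W(\nabla y)$ outside them is at most $\eta$. Modifying $y$ in these balls gives $y_\eta$, equal to $y$ near $\partial\Omega$, with

$$|y_\eta-y|\le\eta,\qquad I(y_\eta)\le I^{\rm qc}(y)+(1+|\Omega|)\eta.$$

By coercivity, $y_\eta\rightharpoonup y$ as $\eta\to0$. Together with Step 1, this proves (i).

*Step 3: lower semicontinuity and existence.* If $W=W^{\rm qc}$, then (i) gives lower semicontinuity. Conversely, suppose that $I$ is lower semicontinuous. A recovery sequence for $y(x)=Ax$ then gives $W(A)\le W^{\rm qc}(A)$. This proves (ii).

By (2.2a), (2.3), Poincaré's inequality and the compact embedding $W^{1,p}(\Omega)\subset C(\overline\Omega)$, a minimizing sequence for $\mathcal J$ on $\mathcal Y$ is bounded. A subsequence converges weakly and uniformly to some $y\in\mathcal Y$. The loading terms pass to the limit, so (i) yields

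$$\mathcal J^{\rm qc}(y)\le\inf_{\mathcal Y}\mathcal J\le\inf_{\mathcal Y}\mathcal J^{\rm qc}.$$

The second inequality holds because recovery sequences keep the boundary values. Thus $y$ minimizes $\mathcal J^{\rm qc}$, and it minimizes $\mathcal J$ when $W$ is quasiconvex.

For $p>d$, the non-interpenetration constraint is closed under weak convergence in $W^{1,p}$ [9]. The direct method and (ii) therefore give a minimizer under this constraint too. ∎

**Remark 3.8 (Role of the return mapping).** Condition (2.2c) enters the cut-off theorem only through Lemma 3.5, which is applied in Step 4 of Section 3.3. Extending the method to the growth $|F|^p+(\det F)^{-s}$ would require an approximate inverse of $b$ with controlled energy. We leave this open.

**Remark 3.9 (Role of the truncation).** The truncated gauge makes $\Lambda_K$ finite, which is what permits the absorption in Step 5. For finite $K$, the constructed maps may reverse orientation on a set of measure $O(1/K)$. Positivity of the determinant almost everywhere is recovered in Step 6, before quasiconvexity is used.
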